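\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Hb}{\overline H}

\title{On ergodicity of randomly kicked Hamilton--Jacobi equations on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider viscous and inviscid Hamilton--Jacobi equations on $\R^d$, forced by independent, spatially homogeneous random kicks. The Hamiltonian is convex, and uniformly convex when the viscosity is positive, but it need not be quadratic. For $d=1$ we show that for every $b\in\R$ there is exactly one stationary solution with asymptotic slope $b$, and that it attracts all initial data with this slope. For this class of equations, this settles the one-dimensional case of a conjecture of Bakhtin and Khanin, known before for the Burgers equation. A stationary solution with any prescribed slope is shown to exist in every dimension. The proofs combine a lower bound for ergodic averages with equicontinuity estimates that are uniform in time. No spatial mixing of the forcing is assumed.
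\end{abstract}

\section{Introduction}

A Markov process on a space that is not locally compact can often be shown to be ergodic by checking two conditions. One is a lower bound for the time averages of its laws. The other, called the \emph{e-property}, is equicontinuity of the transition semigroup, uniformly in time. Lasota and Szarek \cite{LS} used such conditions to construct invariant measures. Komorowski, Peszat and Szarek \cite{KPS} showed that they also give uniqueness and convergence of the ergodic averages, without any strong Feller property.

Here we study ergodicity for the equation
\begin{equation}\label{HJ}
\partial_t\Phi+H(\nabla\Phi)=\nu\Delta\Phi+\sum_{n\in\Z}F_n(x)\,\delta(t-n),\qquad x\in\R^d,
\end{equation}
where $\nu\ge0$ and the $F_n$ are independent copies of a homogeneous random field. For $H(p)=|p|^2/2$, the gradient of $\Phi$ solves the kicked Burgers equation. The slope of $\Phi$ at spatial infinity is conserved, so one expects one stationary regime for each slope. On the torus, results of this kind go back to \cite{Si,EKMS,IK,DS}. Bakhtin and Khanin \cite{BK} conjectured that the same is true on the whole space, for general convex Hamiltonians and for zero or positive viscosity: for every $b\in\R^d$ there should be a unique stationary solution of the form $b\cdot x+o(|x|)$, up to additive constants. This is often called the \emph{one force--one solution principle}.

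On the line, the principle has been proved for the quadratic Hamiltonian. Bakhtin, Cator and Khanin \cite{BCK} treated Poissonian forcing, Bakhtin \cite{Ba} treated kicks with $\nu=0$, and Bakhtin and Li \cite{BL} treated kicks with $\nu>0$. For viscous Burgers equations with forcing that is white in time, see \cite{DGR}, and see \cite{Du} for existence in dimensions two and three. These works rely on structure special to the Burgers equation, such as Galilean invariance, which makes the effective Hamiltonian explicit, and the Hopf--Cole transformation.

Less is known for other Hamiltonians. Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR} studied kicked viscous conservation laws on the line, without convexity. They obtained a unique ergodic homogeneous invariant measure for each slope in an unbounded set, but this set is not identified. Bakhtin and Dow \cite{BD1,BD2} proved differentiability of the effective Lagrangian in several models with nonquadratic convex Hamiltonians. To our knowledge, the principle itself has remained open for such Hamiltonians.

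We prove it for $d=1$; see Theorems \ref{T2} and \ref{T3}. The existence part holds in all dimensions; see Theorem \ref{T1}. Our hypotheses cover $H(p)=|p|^a$ for every $a>1$ when $\nu=0$, and every uniformly convex $H\in C^2$ when $\nu>0$.

The criterion of \cite{KPS} cannot be quoted as it stands. The ergodic averages are tight for locally uniform convergence, and the slope is not continuous in that topology. A limit of the averages could therefore be a mixture of states with wrong slopes. Two ingredients of our proofs loosely resemble those of the criterion. The lower bound concerns the averaged growth of the solution in a moving frame; see (\ref{lower}). It forces every limit to have the right slope. Equicontinuity is used twice: for the rescaled solution maps (Lemma \ref{L3}), and in the statement that solutions with close slopes eventually stay close on bounded sets (Proposition \ref{P2} and (\ref{eprop})).

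Several ideas are borrowed. Strict convexity of the effective Hamiltonian (Proposition \ref{P1}) is the shear argument of \cite{BD1,BD2} in dual form. Averaging in time, and identifying the slope by an extreme point argument, follow work on Busemann functions \cite{DH,JR,GJR} and on correctors \cite{CS}. Squeezing a solution between stationary ones with nearby slopes comes from planar lattice models \cite{GRS,JR}. There it rests on the crossing of paths, and it reaches all directions only under an unproved differentiability hypothesis. A viscous equation with nonquadratic $H$ has neither minimizing paths nor a partition function. We use instead the nonlinear comparison inequality of Lemma \ref{L1}(vii), which works for $\nu=0$ and $\nu>0$ alike.

\section{Main results}

Let $H:\R^d\to\R$ be convex and superlinear, and let $L(v):=\sup_p\{p\cdot v-H(p)\}$. Then $L$ is also finite, convex and superlinear. We normalize $H(0)=0$, so that $L\ge0$. The following hypotheses are in force throughout.

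\begin{itemize}
\item[(H1)] There is a function $\varpi:(0,1]\to[0,\infty)$ with $\varpi(r)/r\to0$ as $r\to0$ such that
\[
L(v+c)+L(v-c)-2L(v)\le2\varpi(|c|)(1+L(v)),\qquad v\in\R^d,\ 0<|c|\le1 .
\]
\item[(H2)] If $\nu>0$, then $H\in C^2$ and $D^2H\ge\kappa I$ for some $\kappa>0$.
\item[(F)] The fields $F_n$, $n\in\Z$, are independent, identically distributed and have continuous realizations. The law of $F_0$ is invariant under all translations of $\R^d$, and
\[
\E\exp\Bigl(\varepsilon_0\sup_{[0,1]^d}|F_0|\Bigr)<\infty\quad\text{for some }\varepsilon_0>0 .
\]
\end{itemize}

\begin{remark}
If $D^2H\ge\kappa I$, then
\begin{equation}\label{Lsc}
L(v+c)+L(v-c)-2L(v)\le|c|^2/\kappa\qquad\text{for all }v,c,
\end{equation}
and (H1) follows. If $H(p)=|p|^a$ with $a>1$, then (H1) holds with $\varpi(r)=Cr^{\min(q,2)}$, where $q=a/(a-1)$. Hypothesis (F) covers continuous homogeneous Gaussian fields, shot noise with a continuous compactly supported profile, and periodic or quasi-periodic fields with uniformly distributed phases.
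\end{remark}

Let $\X$ be the space of continuous functions $\varphi:\R^d\to\R$ with
\[
\|\varphi\|:=\sup_x\frac{|\varphi(x)|}{1+|x|}<\infty .
\]
Write $[\varphi]:=\varphi-\varphi(0)$ and $\ell_b(x):=b\cdot x$. Let
\[
\X_b:=\{\varphi\in\X:\ \varphi(0)=0,\ \varphi(x)=b\cdot x+o(|x|)\text{ as }|x|\to\infty\}.
\]
We regard these as Borel subsets of $C(\R^d)$, with the metric
\[
\rho(\varphi,\psi):=\sum_{R\ge1}2^{-R}\Bigl(1\wedge\sup_{|x|\le R}|\varphi(x)-\psi(x)|\Bigr).
\]

The time-one map of the unforced equation is given by the control formula
\begin{equation}\label{S}
S\varphi(x):=\inf_\alpha\mathbf E\Bigl[\int_0^1L(\alpha_s)\,ds+\varphi(X_1)\Bigr],\qquad
X_s:=x-\int_0^s\alpha_r\,dr+\sqrt{2\nu}\,B_s .
\end{equation}
Here $B$ is an auxiliary Brownian motion with expectation $\mathbf E$, and $\alpha$ runs over progressively measurable controls with $\mathbf E\int_0^1L(\alpha_s)\,ds<\infty$. For $\nu=0$ this is the Hopf--Lax formula
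\[
S\varphi(x)=\min_y\{\varphi(y)+L(x-y)\}.
\]
For $\nu>0$ and $\varphi\in C_b^\infty$, it is the value at time $1$ of the unique bounded classical solution with bounded gradient; see \cite[Chapter IV]{FS}.

We observe (\ref{HJ}) just before each kick. The equation then reads
\begin{equation}\label{rec}
\Phi_{n+1}=S(\Phi_n+F_n).
\end{equation}
For $m\le n$, let $T_{m,n}\varphi$ be the value at time $n$ of the solution with $\Phi_m=\varphi$. The sequence $Z_n:=[T_{0,n}\varphi]$ is a Markov chain, and we denote its transition operator by $P$. We shall see in Section \ref{aux} that it preserves each $\X_b$. Put $Q^N\mu:=N^{-1}\sum_{n=1}^N(P^*)^n\mu$.

\begin{definition}
A \emph{global solution} is a sequence $(\Phi_n)_{n\in\Z}$ in $\X$ that satisfies (\ref{rec}). A random global solution, possibly defined on an extension of the probability space, is \emph{stationary} if $\Phi_0(0)=0$, $\Phi_0$ is independent of $(F_n)_{n\ge0}$, and the law of $(\Phi,F)$ is invariant under the shifts
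\[
\vartheta_{k,z}(\Phi,F):=\bigl(\Phi_{\cdot+k}(\cdot+z)-\Phi_k(z),\ F_{\cdot+k}(\cdot+z)\bigr),\qquad k\in\Z,\ z\in\R^d .
\]
\end{definition}

The first theorem is proved in Section \ref{exist}.

\begin{theorem}\label{T1}
Let $d\ge1$. There is a strictly convex function $\Hb:\R^d\to\R$ such that for every $b\in\R^d$ there is a stationary global solution with
\begin{equation}\label{shape}
\Phi_n(x)=b\cdot x-n\Hb(b)+o(|n|+|x|)\quad\text{as }|n|+|x|\to\infty,\ \text{a.s.}
\end{equation}
Moreover, the measures $Q^N\delta_{\ell_b}$ are tight on $C(\R^d)$, and each of their limit points is an invariant measure carried by $\X_b$.
\end{theorem}

\begin{definition}
A sequence $(\varphi_n)_{n\ge1}$ in $\X$ \emph{has slope $b$} if $\varphi_n(0)=0$ and
\[
\lim_{n\to\infty}\ \sup_y\frac{|\varphi_n(y)-b\cdot y|}{n+|y|}=0 .
\]
\end{definition}

A constant sequence $\varphi_n=\varphi\in\X_b$ has slope $b$. So does $([\Phi_{-n}])_{n\ge1}$ when (\ref{shape}) holds. The next two theorems are proved in Section \ref{unique}.

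\begin{theorem}\label{T2}
Let $d=1$ and $b\in\R$. There is a stationary global solution $\Phi^b$, satisfying (\ref{shape}), such that $\Phi^b_0$ is a function of $(F_n)_{n<0}$ and the following hold.
\begin{itemize}
\item[(i)] Almost surely, for all sequences $(\varphi_n)$ with slope $b$ simultaneously,
\[
[T_{-n,0}\varphi_n]\to\Phi_0^b\quad\text{locally uniformly.}
\]
\item[(ii)] Almost surely, every global solution $\Psi$ such that $([\Psi_{-n}])$ has slope $b$ differs from $\Phi^b$ by a constant. The same conclusion holds for every random global solution $\Psi$ such that the $[\Psi_n]$ have a common law carried by $\X_b$.
\item[(iii)] If $b<b'$, then $\Phi^{b'}_0-\Phi^b_0$ is a.s.\ nondecreasing, and its mean at $x$ is $(b'-b)x$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T3}
Let $d=1$ and $b\in\R$. The chain $(Z_n)$ has exactly one invariant probability measure $\mu_b$ on $\X_b$. For every initial law $\mu$ on $\X_b$, the measures $(P^*)^n\mu$ converge weakly to $\mu_b$, and
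\[
\frac1N\sum_{n=1}^Nf(Z_n)\to\int f\,d\mu_b\quad\text{in probability}
\]
for every bounded continuous $f$ on $C(\R)$. If $f$ is also $\rho$-Lipschitz, then
\begin{equation}\label{eprop}
\limsup_{n\to\infty}|P^nf(\varphi)-P^nf(\varphi')|\le4\operatorname{Lip}(f)\,|b-b'|,\qquad\varphi\in\X_b,\ \varphi'\in\X_{b'} .
\end{equation}
\end{theorem}

\begin{remark}
For $d=1$, the velocity $u=\partial_x\Phi$ solves the kicked conservation law with flux $H$. If $H$ is uniformly convex, the functions in Theorem \ref{T2}(i) are uniformly semiconcave by (\ref{Lsc}). Their derivatives therefore converge almost everywhere. In particular, for constant diffusivity and uniformly convex flux, every mean velocity is admissible; compare \cite{DDGLR}.
\end{remark}

\begin{remark}
We do not prove uniqueness for $d\ge2$. Nor do we treat forcing that is white in time, or viscous equations whose Ham\-il\-to\-nian is not uniformly convex.
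\end{remark}

\section{Some auxiliary results}\label{aux}

Constants $C$ are deterministic. They may depend on $d,\nu,H$, the law of $F_0$, a fixed slope, and any parameters shown as subscripts.

\subsection{The unforced equation}

For $\theta\ge1/2$, let $S^\theta$ and $T^\theta_{m,n}$ be defined as $S$ and $T_{m,n}$, with $\theta L$ in place of $L$. Put $\beta:=\kappa/(2\nu)$ if $\nu>0$, and $\beta:=1$ if $\nu=0$. Define
\[
\Theta(\varphi,\psi):=\varphi+e^{\beta(\varphi-\psi)} .
\]

\begin{lemma}\label{L1}
Each $S^\theta$ maps $\X$ into itself, and the following hold for functions in $\X$.
\begin{itemize}
\item[(i)] $S^\theta$ preserves order and commutes with translations and with the addition of constants. The map $(\theta,\varphi)\mapsto S^\theta\varphi(x)$ is concave. Also $S\ell_b=\ell_b-H(b)$.
\item[(ii)] If $\varphi$ is $K$-Lipschitz and $\theta\in[1/2,1]$, then $|S^\theta\varphi-\varphi|\le C_K$.
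\item[(iii)] The functions $S\varphi$ with $\|\varphi\|\le M$ are uniformly bounded and uniformly Lipschitz on each ball. If $\varphi_j\to\varphi$ locally uniformly and $\sup_j\|\varphi_j\|<\infty$, then $S\varphi_j\to S\varphi$ locally uniformly.
\item[(iv)] For $0<|c|\le1$ and $\varpi=\varpi(|c|)$,
\[
\tfrac12\bigl(S\varphi(x+c)+S\psi(x-c)\bigr)\le S^{1+\varpi}\bigl(\tfrac12(\varphi+\psi)\bigr)(x)+\varpi .
\]
\item[(v)] If $\varphi$ is affine or belongs to the range of $S$, then for all $x,y$ and $f\in\X$,
\[
S(\varphi+f)(x)\le\varphi(y)+L(x-y)+\mathbf Ef(y+\sqrt{2\nu}B_1)+C .
\]
\item[(vi)] If $d=1$ and $\psi-\varphi$ is nondecreasing, then so is $S\psi-S\varphi$.
\item[(vii)] If $\chi\le\Theta(\varphi,\psi)$, then $S\chi\le\Theta(S\varphi,S\psi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate from (\ref{S}), since an infimum of affine functions is concave. For the upper bound in (ii), take $\alpha=0$. For the lower bound, use that $\frac12L(v)-K|v|$ is bounded below. Comparison with $\pm M(1+|x|)$ then shows that $S^\theta\varphi$ has at most linear growth.

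(iii) Let $\|\varphi\|\le M$ and $|x|\le R$. Since $L$ is superlinear, the infimum in (\ref{S}) may be restricted to controls with $\mathbf E\int_0^1L(\alpha_s)\,ds\le C_{M,R}$. Hypothesis (H1) and convexity give
\[
L(v+c)\le L(v)+C|c|(1+L(v)),\qquad|c|\le1 .
\]
The control $\alpha+c$, started from $x+c$, has the same endpoint as $\alpha$ started from $x$. This gives the Lipschitz bound. The endpoints of the restricted controls are uniformly integrable, which gives the convergence. The same argument shows that $S^\theta\varphi$ is continuous.

(iv) Given a control $\alpha$ started from $x$, use $\alpha\pm c$ from $x\pm c$ and apply (H1).

(v) Take $\alpha\equiv x-y$. This suffices if $\nu=0$ or $\varphi$ is affine. If $\nu>0$ and $\varphi$ is in the range of $S$, then the proof of (iv), with (\ref{Lsc}) in place of (H1), gives
\[
\varphi(y+c)+\varphi(y-c)-2\varphi(y)\le|c|^2/\kappa\quad\text{for all }c .
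\]
By the symmetry of $B_1$, it follows that $\mathbf E\varphi(y+\sqrt{2\nu}B_1)\le\varphi(y)+\nu d/\kappa$.

(vi) Let $x<x'$. Let $X$ and $X'$ be controlled paths from $x$ and $x'$, driven by the same $B$. Their difference is absolutely continuous. Hence $X\wedge X'$ and $X\vee X'$ are controlled paths from $x$ and $x'$, and at almost every time their two controls are the original two, in some order. Moreover,
\[
\psi(X_1\wedge X_1')+\varphi(X_1\vee X_1')\le\psi(X_1')+\varphi(X_1).
\]
Therefore $S\psi(x)+S\varphi(x')\le S\psi(x')+S\varphi(x)$.

(vii) Suppose first that $\nu=0$, and let $y$ be a minimizer for $S\varphi(x)$. Then $S\psi(x)\le\psi(y)+L(x-y)$, so $\varphi(y)-\psi(y)\le S\varphi(x)-S\psi(x)$. Thus
\[
S\chi(x)\le L(x-y)+\varphi(y)+e^{\beta(\varphi(y)-\psi(y))}\le\Theta(S\varphi,S\psi)(x).
\]

Now let $\nu>0$ and $\varphi,\psi\in C_b^\infty$. Let $U,V$ be the classical solutions of the unforced equation with these data. Put $w:=V-U$ and
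\[
\mathcal L:=\partial_t+\nabla H(\nabla U)\cdot\nabla-\nu\Delta .
\]
By (H2), $\mathcal Lw\le-\frac\kappa2|\nabla w|^2$. Hence $z:=e^{-\beta w}$ satisfies
\[
\mathcal Lz=-\beta z\,\mathcal Lw-\nu\beta^2z|\nabla w|^2\ge\beta z\bigl(\tfrac\kappa2-\nu\beta\bigr)|\nabla w|^2=0 .
\]
By the convexity of $H$,
\[
\partial_t(U+z)+H(\nabla U+\nabla z)-\nu\Delta(U+z)\ge\mathcal Lz\ge0 .
\]
So $\Theta(U,V)=U+z$ is a bounded supersolution with bounded gradient. The comparison principle gives $S\Theta(\varphi,\psi)\le\Theta(S\varphi,S\psi)$.

For general data, choose $\varphi_j,\psi_j\in C_b^\infty$ converging locally uniformly to $\varphi,\psi$, with bounded norms. Put $\chi_j:=\chi\wedge\Theta(\varphi_j,\psi_j)$. Then $\chi\wedge\varphi_j\le\chi_j\le\chi$, so the norms of $\chi_j$ are bounded, and $\chi_j\to\chi$ locally uniformly. We have $S\chi_j\le\Theta(S\varphi_j,S\psi_j)$, and (iii) allows us to pass to the limit.
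\end{proof}

\subsection{Estimates for the kicked equation}

\begin{lemma}\label{L2}
There are a constant $C_0$ and an integrable random variable $\Gamma=\Gamma(F)\ge0$ such that, for all integers $m<n$ and all $y_m,\dots,y_n\in\R^d$,
\[
\sum_{k=m}^{n-1}|F_k(y_k)|\le\Gamma+C_0\log(2+|n|+|y_n|)+C_0\sum_{k=m}^{n-1}(1+|y_{k+1}-y_k|).
\]
\end{lemma}

\begin{proof}
For $z\in\Z^d$, let $f_k(z)$ be the maximum of $|F_k|$ on $z+[0,1]^d$. Consider
\[
Y:=\sum_{m<n}\ \sum_{z_m,\dots,z_n\in\Z^d}(2+|n|+|z_n|)^{-d-2}\prod_{k=m}^{n-1}e^{\varepsilon_0f_k(z_k)-A(1+|z_{k+1}-z_k|)} .
\]
The factors in each product are independent. Hence $\E Y<\infty$ once $A$ is so large that
\[
\E e^{\varepsilon_0f_0(0)}\sum_{z\in\Z^d}e^{-A(1+|z|)}<1 .
\]
Each term of the sum is at most $Y$. The lemma follows with $\Gamma:=\varepsilon_0^{-1}\log(1+Y)$, on taking for $z_k$ the integer part of $y_k$.
\end{proof}

From now on we work on the event $\Gamma<\infty$. There each $F_k$ grows at most logarithmically. If $\varphi\in\X_b$, then for every $\varepsilon>0$ the function $\varphi+F_k$ lies between the Lipschitz functions $\ell_b\pm(\varepsilon|x|+\mathrm{const})$. By Lemma \ref{L1}(ii), the chain therefore preserves $\X_b$.

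Since $\Theta(\varphi+f,\psi+f)=\Theta(\varphi,\psi)+f$, parts (vi) and (vii) of Lemma \ref{L1} remain true with $T_{m,n}$ in place of $S$. Likewise, $T^\theta_{m,n}\varphi(x)$ is monotone in $\varphi$ and concave in $(\theta,\varphi)$.

\begin{lemma}\label{L3}
\begin{itemize}
\item[(i)] If $|\varphi(y)|\le a+M|y|$ for all $y$, $m<n$ and $\theta\in[1/2,1]$, then
\[
|T^\theta_{m,n}\varphi(x)|\le a+\Gamma+C_M(|m|+|n|+|x|).
\]
\item[(ii)] Let $n\ge1$ and $0\le\varepsilon\le1$. If $|\varphi(y)|,|\psi(y)|\le M(n+|y|)$ and $|\varphi(y)-\psi(y)|\le\varepsilon(n+|y|)$ for all $y$, then
\[
|T_{-n,0}\varphi(x)-T_{-n,0}\psi(x)|\le\varepsilon\bigl(2\Gamma+C_M(n+|x|)\bigr).
\]
\item[(iii)] Let $\Phi$ be a global solution for the kicks $F$, some of which may be replaced by zero. If $m<n$ and $|x-y|\le n-m$, then
\[
\Phi_n(x)\le\Phi_m(y)+\Gamma+C\bigl(n-m+\log(2+|n|+|x|)\bigr).
\]
\end{itemize}
\end{lemma}

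\begin{proof}
(i) Put $K:=M+C_0$ and $U_m:=\varphi$. For $k>m$, let
\[
U_k(x):=\inf\Bigl\{\varphi(y_m)+\sum_{j=m}^{k-1}\bigl(F_j(y_j)+K|y_{j+1}-y_j|\bigr):\ y_k=x\Bigr\}.
\]
By Lemma \ref{L2}, $U_k(x)\ge-a-\Gamma-C_M(|m|+|k|+|x|)$. The function $U_{k+1}$ is $K$-Lipschitz and does not exceed $U_k+F_k$. Lemma \ref{L1}(ii) and induction give
\[
T^\theta_{m,k}\varphi\ge U_k-C_K(k-m).
\]
The upper bound is obtained in the same way, with a supremum and $-K$.

(ii) Write $T=T_{-n,0}$ and $w(y)=n+|y|$. By monotonicity and concavity,
\[
T\varphi\ge T(\psi-\varepsilon w)\ge(1-\varepsilon)T\psi+\varepsilon T(\psi-w).
\]
Apply (i) to $T\psi$ and $T(\psi-w)$, and then exchange $\varphi$ and $\psi$.

(iii) Let $y=y_m,\dots,y_n=x$ be equally spaced points on a segment. Iterate Lemma \ref{L1}(v) along them. To bound the kicks, apply Lemma \ref{L2} to the points $y_k+\sqrt{2\nu}B_1$, $m\le k<n$, followed by $x$, and take the expectation $\mathbf E$.
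\end{proof}

Part (ii) says that the maps $n^{-1}T_{-n,0}$ are equicontinuous at the macroscopic scale, uniformly in $n$.

\section{Proof of Theorem \ref{T1}}\label{exist}

\subsection{The effective Hamiltonian}

Define
\[
h(b,F):=\limsup_{n\to\infty}\Bigl(-\frac1nT_{-n,0}\ell_b(0)\Bigr).
\]
By Lemma \ref{L3}(i) and concavity, this is a finite convex function of $b$.

\begin{proposition}\label{P1}
There is a deterministic, strictly convex function $\Hb$ such that, almost surely, $h(b,F)=\Hb(b)$ for all $b$.
\end{proposition}

\begin{proof}
By Lemma \ref{L1}(v), the difference $T_{-n,0}\ell_b(0)-T_{-n,-1}\ell_b(0)$ is bounded above, uniformly in $n$, by a finite random variable. Hence $h(b,F)\ge h(b,F_{\cdot-1})$. The two sides have the same law, so they are a.s.\ equal. The time shift of $F$ is ergodic, so $h(b,F)$ is a.s.\ a constant $\Hb(b)$. By convexity in $b$, this holds for all $b$ simultaneously.

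Fix $b$, $\delta\ne0$ and $0<|c|\le1$, and write $\varpi=\varpi(|c|)$. The sheared kicks $F_k^\pm(x):=F_k(x\mp kc)$ have the same joint law as $F$, by (F). Let $T^\pm$ be their solution maps. For $-n\le k\le0$, put
\[
A_k^\pm(x):=T^\pm_{-n,k}\ell_{b\pm\delta}(x\pm kc).
\]
Then
\[
A^\pm_{k+1}(x)=S(A_k^\pm+F_k)(x\pm c),\qquad
\tfrac12(A^+_{-n}+A^-_{-n})=\ell_b-n\,\delta\cdot c .
\]
By Lemma \ref{L1}(iv) and induction,
\[
\tfrac12\bigl(A_0^+(0)+A_0^-(0)\bigr)\le T^{1+\varpi}_{-n,0}\ell_b(0)-n\,\delta\cdot c+n\varpi .
\]
Concavity in $\theta$ and Lemma \ref{L3}(i) give
\[
T^{1+\varpi}_{-n,0}\ell_b(0)-T_{-n,0}\ell_b(0)\le2\varpi\bigl(T_{-n,0}\ell_b(0)-T^{1/2}_{-n,0}\ell_b(0)\bigr)\le\varpi(4\Gamma+Cn).
\]
Combine these inequalities, divide by $-n$ and take upper limits. We obtain
\[
\Hb(b)\le\tfrac12\bigl(\Hb(b+\delta)+\Hb(b-\delta)\bigr)-\delta\cdot c+C\varpi(|c|),
\]
with $C$ independent of $c$. For $c=r\delta/|\delta|$ with $r$ small, the last two terms have a negative sum. Thus $\Hb$ is strictly convex.
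\end{proof}

\subsection{Construction of a stationary solution}

Fix $b\in\R^d$. The argument has four steps.

\medskip\noindent\textsc{Step I} (The lower bound).
Put
\[
\Phi_n^*:=T_{0,n}\ell_b\quad(n\ge0),\qquad\Phi_n^*:=\ell_b-nH(b)\quad(n<0).
\]
This is a global solution for the kicks $F_n\mathbf 1_{\{n\ge0\}}$. Let $J$ be uniform on $\{1,\dots,N\}$ and independent of $F$. Define
\[
\Phi^N_n:=\Phi^*_{n+J}-\Phi^*_J(0),\qquad F^N_n:=F_{n+J}.
\]
Then $F^N$ has the law of $F$, and $\Phi^N_0$ has the law $Q^N\delta_{\ell_b}$.

By translation invariance, $\E\Phi_n^*(v)=\E\Phi_n^*(0)+b\cdot v$. Hence
\[
\E\Phi_1^N(v)=b\cdot v+\frac1N\bigl(\E\Phi^*_{N+1}(0)-\E\Phi^*_1(0)\bigr).
\]
The variable $\Phi_n^*(0)$ has the law of $T_{-n,0}\ell_b(0)$, and $n^{-1}|T_{-n,0}\ell_b(0)|\le\Gamma+C$. Fatou's lemma therefore yields the lower bound for the ergodic averages
\begin{equation}\label{lower}
\liminf_{N\to\infty}\E\Phi^N_1(v)\ge b\cdot v-\Hb(b),\qquad v\in\R^d .
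\end{equation}
On the other hand, Lemma \ref{L1}(v) gives
\begin{equation}\label{upper}
\Phi_1^N(v)\le L(v)+C+\mathbf E|F_0^N(\sqrt{2\nu}B_1)| .
\end{equation}
The right side is integrable, and its law does not depend on $N$.

\medskip\noindent\textsc{Step II} (Passage to the limit).
Let $D_j:=\Phi^*_{j+1}(0)-\Phi^*_j(0)$. By Lemma \ref{L1}(v), $\E D_j^+\le C$. By Lemma \ref{L3}(i), $\sum_{j=0}^{2N-1}\E D_j\ge-CN$. Therefore
\[
\sum_{j=-N}^{2N-1}\E|D_j|\le CN .
\]
The Hardy--Littlewood weak type inequality on $\Z$, applied for fixed $F$, gives
\[
\mathbb P\Bigl(\max_{1\le|k|\le N}\frac{|\Phi^N_k(0)|}{|k|}>\lambda\Bigr)\le\frac C\lambda .
\]
For $|k|>N$, Lemma \ref{L3}(i) gives $|\Phi_k^N(0)|\le2\Gamma+C|k|$. So the variables $M_N:=\sup_{k\ne0}|\Phi^N_k(0)|/|k|$ are tight.

Given $(n,y)$, let $k:=\lceil|y|\rceil+1$. Use Lemma \ref{L3}(iii) to bound $\Phi_n^N(y)$ from above in terms of $\Phi^N_{n-k}(0)$, and from below in terms of $\Phi^N_{n+k}(0)$. This gives
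\[
|\Phi^N_n(y)|\le\Gamma(F^N)+C(1+M_N)(1+|n|+|y|).
\]
Thus $\|\Phi_n^N\|$ is tight for each $n$, and so is $\|F_n^N\|$. By (\ref{rec}) and Lemma \ref{L1}(iii), the pairs $(\Phi^N,F^N)$ are tight in $C(\R^d)^\Z\times C(\R^d)^\Z$.

Pass to a subsequence along which these pairs, together with all the norms, converge in law. Realize the convergence almost surely, and call the limit $(\Phi,F)$. Since $J\to\infty$ in probability, Lemma \ref{L1}(iii) shows that $\Phi$ is a global solution for $F$.

The law of $(\Phi^N,F^N)$ is invariant under $\vartheta_{0,z}$. Under $\vartheta_{1,0}$ it changes by at most $2/N$ in total variation. Also, $\Phi_0^N$ is independent of $(F^N_n)_{n\ge0}$. Hence $\Phi$ is stationary.

By (\ref{upper}), the positive parts of $\Phi^N_1(v)$ are uniformly integrable. By (\ref{lower}) and Fatou's lemma, $\Phi_1(v)$ is integrable and
\begin{equation}\label{lower2}
\E\Phi_1(v)\ge b\cdot v-\Hb(b),\qquad v\in\R^d .
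\end{equation}
By stationarity, every increment $\Phi_n(x)-\Phi_m(y)$ is then integrable.

\medskip\noindent\textsc{Step III} (Linear growth).
We show that there are integrable random variables $p\in\R^d$ and $g\in\R$ such that
\begin{equation}\label{shape2}
\Phi_n(x)=p\cdot x-ng+o(|n|+|x|)\quad\text{a.s.}
\end{equation}
For $w=(n,z)\in\Z^{1+d}$, write $\Phi(w):=\Phi_n(z)$. By Birkhoff's theorem, $\Lambda(w):=\lim_{k\to\infty}\Phi(kw)/k$ exists a.s.\ and in $L^1$. The law of $\Phi(kw+w')-\Phi(kw)$ does not depend on $k$, so $\Lambda(w)$ is invariant under every $\vartheta_{w'}$. Dividing the identity
\[
\Phi(kw+kw')=\Phi(kw)+\Phi(kw')\circ\vartheta_{kw}
\]
by $k$ and passing to the limit in $L^1$, we find that $\Lambda$ is additive. So $\Lambda(n,z)=p\cdot z-ng$, and we extend $\Lambda$ to $\R^{1+d}$ by this formula.

Fix a large integer $j$. Let $\mathcal G$ be the set of points $kw$ with $k\in\{0,1,\dots\}$, $w\in\Z^{1+d}$ and $|w|_\infty=j$. It lies on finitely many rays, so $\Phi(w)-\Lambda(w)=o(|w|)$ on $\mathcal G$. Every point of supremum norm at most $2R$ is within distance $r:=2R/j+j$ of $\mathcal G$, in that norm.

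Let $|(n,x)|_\infty=R$ be large. Choose points $(n_\pm,x_\pm)\in\mathcal G$ within distance $r$ of $(n\pm(d+1)r,x)$. Then $|x-x_\pm|\le|n-n_\pm|\le(d+2)r$. Apply Lemma \ref{L3}(iii) from time $n_-$ to $n$, and from $n$ to $n_+$. It gives
\[
|\Phi_n(x)-\Lambda(n,x)|\le C(1+|p|+|g|)\,r+o(R).
\]
Divide by $R$, let $R\to\infty$ and then $j\to\infty$. This proves (\ref{shape2}). The ergodic theorem for $\vartheta_{1,v}$ now also gives
\begin{equation}\label{mean}
\E\Phi_1(v)=\E(p\cdot v-g),\qquad v\in\R^d .
\end{equation}

\medskip\noindent\textsc{Step IV} (Identification of the slope).
By (\ref{shape2}),
\[
\sup_y\frac{|\Phi_{-n}(y)-ng-p\cdot y|}{n+|y|}\to0 .
\]
Since $T_{-n,0}\Phi_{-n}=\Phi_0$, Lemma \ref{L3}(ii) shows that a.s.
\begin{equation}\label{hom0}
\frac1nT_{-n,0}\ell_p\to-g\quad\text{locally uniformly.}
\end{equation}
Thus $g=h(p,F)=\Hb(p)$ a.s., by Proposition \ref{P1}. Let $v$ be a subgradient of $\Hb$ at $b$. From (\ref{lower2}) and (\ref{mean}),
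\[
\E\bigl[\Hb(p)-\Hb(b)-v\cdot(p-b)\bigr]\le0 .
\]
By strict convexity, the expression in brackets is nonnegative and vanishes only at $p=b$. Hence $p=b$ a.s., and (\ref{shape2}) becomes (\ref{shape}).

The law of $\Phi_0$ is invariant for $P$ and is carried by $\X_b$. The construction can be carried out within any given subsequence of $N$, so every limit point of $Q^N\delta_{\ell_b}$ has these two properties. Theorem \ref{T1} is proved.\qed

\medskip
We record two consequences. First, (\ref{shape}) and the ergodic theorem for $\vartheta_{0,x}$ give
\begin{equation}\label{meanx}
\E\Phi_0(x)=b\cdot x .
\end{equation}
Second, let $\Omega_0$ be the set of kick sequences for which $\Gamma<\infty$ and $n^{-1}T_{-n,0}\ell_b\to-\Hb(b)$ locally uniformly for all rational $b$. It has probability one by (\ref{hom0}). Lemma \ref{L3}(ii) and the continuity of $\Hb$ show that on $\Omega_0$, for every $b\in\R^d$ and every sequence $(\varphi_n)$ with slope $b$,
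\begin{equation}\label{hom}
T_{-n,0}\varphi_n=-n\Hb(b)+o(n)\quad\text{locally uniformly.}
\end{equation}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{unique}

In this section $d=1$.

\subsection{Asymptotic ordering of solutions}

Initial data with different slopes need not have ordered derivatives. The next result shows that the corresponding solutions become ordered in this sense on bounded sets.

\begin{proposition}\label{P2}
Let $F\in\Omega_0$ and $b<b'$. Suppose that $(\varphi_n)$ has slope $b$ and $(\psi_n)$ has slope $b'$. Then there are nondecreasing functions $G_n$ such that
\[
T_{-n,0}\psi_n-T_{-n,0}\varphi_n-G_n\to0\quad\text{locally uniformly.}
\]
\end{proposition}

\begin{proof}
We raise each initial datum on a half-line, so that the difference of the two becomes increasing. We then show that neither change is felt near the origin at time $0$. Write $T=T_{-n,0}$ and $\eta:=(b'-b)/2$. By strict convexity,
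\[
s_1:=\frac{\Hb(b+\eta)-\Hb(b)}\eta<s_2:=\frac{\Hb(b')-\Hb(b'-\eta)}\eta .
\]
Choose $s_1<a_1<a<a_2<s_2$. Write
\[
\psi_n(y)-\varphi_n(y)=2\eta y+e_n(y),\qquad|e_n(y)|\le\varepsilon_n(n+|y|),\quad\varepsilon_n\to0 .
\]
Define
\[
\tilde\varphi_n(y):=\varphi_n(y)+\bigl(e_n(y)-y-an\bigr)^+,\qquad
\tilde\psi_n(y):=\psi_n(y)+\bigl(y+an-e_n(y)\bigr)^+ .
\]
Then $\tilde\psi_n(y)-\tilde\varphi_n(y)=(2\eta+1)y+an$ is increasing. By Lemma \ref{L1}(vi), the function $G_n:=T\tilde\psi_n-T\tilde\varphi_n$ is nondecreasing. It remains to show that $T\tilde\varphi_n-T\varphi_n$ and $T\tilde\psi_n-T\psi_n$ tend to zero locally uniformly.

On the half-line $y\ge-a_1n$, the ratio $(y+an)/(n+|y|)$ is bounded below by a positive constant independent of $n$. So, for large $n$, the difference $\tilde\varphi_n-\varphi_n$ vanishes there. Everywhere, it is at most a constant times $n+|y|$. Hence there is $K$ such that, for large $n$,
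\[
0\le\tilde\varphi_n(y)-\varphi_n(y)\le Kn\,e^{-\beta\eta(y+a_1n)},\qquad y\in\R .
\]
The upper bound says that
\[
\tilde\varphi_n\le\Theta\bigl(\varphi_n,\ \varphi_n+\ell_\eta+\eta a_1n-\beta^{-1}\log(Kn)\bigr).
\]
By monotonicity and Lemma \ref{L1}(vii),
\[
0\le T\tilde\varphi_n-T\varphi_n\le Kn\exp\bigl\{\beta\bigl(T\varphi_n-T(\varphi_n+\ell_\eta)-\eta a_1n\bigr)\bigr\}.
\]
The sequence $(\varphi_n+\ell_\eta)$ has slope $b+\eta$. By (\ref{hom}), the right side equals
\[
Kn\exp\{-\beta\eta(a_1-s_1)n+o(n)\},
\]
locally uniformly, and so tends to zero.

Similarly, for large $n$ the difference $\tilde\psi_n-\psi_n$ vanishes for $y\le-a_2n$, and
\[
0\le\tilde\psi_n(y)-\psi_n(y)\le Kn\,e^{\beta\eta(y+a_2n)},\qquad y\in\R .
\]
The same argument gives
\begin{align*}
0\le T\tilde\psi_n-T\psi_n&\le Kn\exp\bigl\{\beta\bigl(T\psi_n-T(\psi_n-\ell_\eta)+\eta a_2n\bigr)\bigr\}\\
&=Kn\exp\{-\beta\eta(s_2-a_2)n+o(n)\}.
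\end{align*}
This also tends to zero locally uniformly.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

For each $c\in\{b\}\cup\{b\pm1/j:j\ge1\}$, take a stationary solution $\Phi^c$ from Theorem \ref{T1}. Realize all of them on one probability space with the same kicks, for instance by making them conditionally independent given $F$. Almost surely, each sequence $([\Phi^c_{-n}])$ has slope $c$, and
\[
[T_{-n,0}[\Phi^c_{-n}]]=\Phi^c_0 .
\]
By Proposition \ref{P2}, the difference $\Phi_0^{c'}-\Phi_0^c$ is nondecreasing when $c<c'$. It vanishes at the origin, so (\ref{meanx}) gives
\begin{equation}\label{lip}
\E\sup_{|x|\le R}|\Phi_0^{c'}(x)-\Phi_0^c(x)|\le2R(c'-c).
\end{equation}
The variables
\[
\Delta_j(R):=\sup_{|x|\le R}\bigl|\Phi_0^{b+1/j}(x)-\Phi_0^{b-1/j}(x)\bigr|
\]
are nonincreasing in $j$. By (\ref{lip}), almost surely they tend to zero for every $R$.

Fix an outcome for which all of the above holds and $F\in\Omega_0$. Let $(\varphi_n)$ be any sequence with slope $b$, and put $U_n:=[T_{-n,0}\varphi_n]$. Apply Proposition \ref{P2} to the slopes $b-1/j<b$ and $b<b+1/j$. We get
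\[
\Phi_0^{b-1/j}(x)-o(1)\le U_n(x)\le\Phi_0^{b+1/j}(x)+o(1)
\]
as $n\to\infty$, uniformly for $0\le x\le R$. For $-R\le x\le0$, the same holds with the two stationary solutions exchanged. The function $\Phi^b_0$ lies between the same bounds. Therefore
\[
\limsup_{n\to\infty}\ \sup_{|x|\le R}|U_n(x)-\Phi_0^b(x)|\le\Delta_j(R)\quad\text{for every }j .
\]
This proves the convergence in (i).

Taking $\varphi_n=\ell_b$, we see that $\Phi_0^b$ is a.s.\ a function of $(F_n)_{n<0}$. By stationarity, each $[\Phi_k^b]$ is a function of $F$, and (\ref{rec}) determines the constants $\Phi_k^b(0)$. So $\Phi^b$ is defined on the original probability space, and (i) is a statement about $F$ alone. By Fubini's theorem, it holds for almost every $F$.

For (ii), note that (i) holds a.s.\ for all time shifts of $F$. If $([\Psi_{-n}])$ has slope $b$, then so does $([\Psi_{k-n}])_{n\ge1}$ for each $k$. Thus $[\Psi_k]=[\Phi^b_k]$ for all $k$. By (\ref{rec}), the constant $\Psi_k-\Phi^b_k$ does not depend on $k$.

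Suppose next that the $[\Psi_n]$ have a common law carried by $\X_b$. Then, for each $k$,
\[
\sup_y\frac{|[\Psi_{k-n}](y)-by|}{n+|y|}\to0
\]
in probability, and hence almost surely along a subsequence. Apply (i) to the sequence that equals $[\Psi_{k-n}]$ along this subsequence and $\ell_b$ elsewhere. Again $[\Psi_k]=[\Phi^b_k]$.

Finally, (iii) follows from Proposition \ref{P2} and (\ref{meanx}), as at the start of the proof.\qed

\subsection{Proof of Theorem \ref{T3}}

Let $\mu_b$ be the law of $\Phi_0^b$. It is invariant and carried by $\X_b$. Let $\varphi$ have a law $\mu$ on $\X_b$ and be independent of $F$. The pair $(Z_n,[\Phi_n^b])$ has the same law as $([T_{-n,0}\varphi],\Phi^b_0)$. By Theorem \ref{T2}(i),
\[
\rho(Z_n,[\Phi^b_n])\to0\quad\text{in probability.}
\]
Hence $(P^*)^n\mu\to\mu_b$ weakly. If $\mu$ is invariant, this forces $\mu=\mu_b$.

For bounded continuous $f$, the same equality in law shows that $\E|f(Z_n)-f([\Phi_n^b])|\to0$. The sequence $([\Phi_n^b])$ is a stationary factor of the i.i.d.\ sequence $(F_n)$, so it is ergodic. The law of large numbers now follows from Birkhoff's theorem.

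Lastly, by Theorem \ref{T2}(iii), the bound (\ref{lip}) holds for any two slopes. The left side of (\ref{eprop}) is therefore at most
\[
\operatorname{Lip}(f)\,\E\rho(\Phi_0^b,\Phi_0^{b'})\le\operatorname{Lip}(f)\sum_{R\ge1}2^{-R}\,2R\,|b-b'|=4\operatorname{Lip}(f)\,|b-b'| .\qquad\qed
\]

\end{document}
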